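\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{choice}[thm]{Choice}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\newcommand{\tHam}{\widetilde{\Ham}}
\newcommand{\tphi}{\widetilde\phi}
\newcommand{\tpsi}{\widetilde\psi}
\newcommand{\ev}{\mathrm{ev}}

\begin{document}

\title[Heavy fibers and the Hofer diameter]
{Heavy fibers of circle-valued maps and the diameter of the Hofer metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
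We prove that the Hamiltonian diffeomorphism group of every closed symplectic
manifold $(M,\omega)$ with nonzero first Betti number has infinite Hofer
diameter. Nothing is assumed about $\omega$, about holomorphic spheres or about
Hamiltonian loops. In fact every nonzero class in $H^1(M;\Z)$ is represented by
a map $\theta:M\to S^1$ for which $F\mapsto\phi^1_{F\circ\theta}$ is an
\emph{isometric} embedding of $C^\infty(S^1)/\R$. Such an embedding also exists
when $\pi_1(M)$ surjects onto a nontrivial amalgam of finite groups. The proof
has two ingredients. The first is that all fibers of an essential circle-valued
map become heavy in a finite cyclic cover; this comes from the PSS isomorphism,
the Mayer--Vietoris sequence and a divisibility argument. The second is that
Hamiltonian loops are invisible to the asymptotic spectral norm of any local
factor of quantum cohomology, semisimple or not.
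\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Floer theory of a small Hamiltonian reduces to the Morse theory of a
function, and much of what is known about the geometry of the Hamiltonian
diffeomorphism group comes out of this reduction. (See \cite{PSS},
\cite{schwarz}, \cite{oh:construction}, \cite{oh:dmj} for instance.) Far less
is understood about the same flows over long times. It is not even known in
general whether a Hamiltonian flow can travel arbitrarily far from the identity.
The purpose of this article is to show that it can on every closed symplectic
manifold whose first Betti number is nonzero.

In \cite{oh-zhu1,oh-zhu2}, Oh and Zhu analyze Floer equations which have the
form
\[
\frac{\partial u}{\partial\tau}
+J\Big(\frac{\partial u}{\partial t}-\varepsilon X_f(u)\Big)=0
\]
on a long cylinder, in the adiabatic limit $\varepsilon\to0$. Their gluing
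theorems give a proof that the PSS map from quantum cohomology to Floer
cohomology is an isomorphism. The degeneration which they reverse arose in Oh's
study \cite{oh:dmj} of spectral invariants and of the \emph{Hofer norm}
\[
\|\phi\|=\inf\Big\{\int_0^1\osc H_t\,dt\ \Big|\ \phi^1_H=\phi\Big\},
\qquad \osc=\max-\min ,
\]
on $\Ham(M,\omega)$. Here $\phi_H^t$ denotes the flow of $H$. The formula
$d(\phi,\psi)=\|\phi^{-1}\psi\|$ defines a bi-invariant metric
\cite{hofer,LM:energy}. At small scales this metric is computed by the function
alone: for each smooth $f$,
\begin{equation}\label{eq:small}
\|\phi^1_{\varepsilon f}\|=\varepsilon\osc f
\end{equation}
when $\varepsilon>0$ is sufficiently small \cite{mcduff:variants,oh:dmj}.

For large $\varepsilon$ the equality \eqref{eq:small} can fail completely; the
flow of the height function on $S^2$ returns to the identity. There are two
difficulties in finding functions for which it persists. Nonconstant periodic
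orbits appear, so that the Floer complex is no longer computable. Moreover Floer
theory measures paths, and the infimum defining $\|\phi\|$ runs over all homotopy
classes of paths, about which little is known. We will overcome both for
functions that factor through maps of the following kind.

\begin{defn}[Essential map]
Let $S^1=\R/\Z$. A smooth map $\theta:M\to S^1$ is \emph{essential} if it is not
homotopic to a constant.
\end{defn}

Essential maps exist if and only if $b_1(M)>0$. They are allowed to have
arbitrary critical points.

\subsection{The diameter problem and the main result}

Throughout the paper symplectic manifolds are closed, connected and of positive
dimension. The following is one of the oldest problems on the Hofer metric
(see \cite[Chapter 7]{polterovich:book} and \cite[Chapter 14]{MS}).

\begin{conj}\label{conj}
The group $\Ham(M,\omega)$ has infinite Hofer diameter for every $(M,\omega)$.
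\end{conj}

For any smooth $\theta:M\to S^1$, the functions $F\circ\theta$ with
$F\in C^\infty(S^1)$ Poisson commute. Therefore
\[
\Phi_\theta:C^\infty(S^1)/\R\to\Ham(M,\omega),\qquad
\Phi_\theta(F)=\phi^1_{F\circ\theta}
\]
is a group homomorphism. Our main theorem is the following.

\begin{thm}\label{thm:main}
Let $(M,\omega)$ be a closed symplectic manifold with $b_1(M)>0$. Then
$\Ham(M,\omega)$ has infinite Hofer diameter. More precisely, let
$\theta:M\to S^1$ be any essential map.
\begin{enumerate}
\item There is $\kappa>0$ such that for all $F,F'\in C^\infty(S^1)$,
\[
\kappa\,\osc(F-F')\le d\big(\Phi_\theta(F),\Phi_\theta(F')\big)\le\osc(F-F').
\]
\item There is a smooth map $\sigma:S^1\to S^1$ of degree one such that for
$\vartheta=\sigma\circ\theta$ and all $F,F'\in C^\infty(S^1)$,
\begin{equation}\label{eq:isometry}
d\big(\Phi_{\vartheta}(F),\Phi_{\vartheta}(F')\big)=\osc(F-F').
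\end{equation}
\end{enumerate}
\end{thm}

Thus \eqref{eq:small} holds for every $\varepsilon>0$ when $f=F\circ\vartheta$.
These flows minimize length for all time, among paths in all homotopy classes.

Take $F_1,F_2,\ldots\in C^\infty(S^1)$ with disjoint supports and with
$\max F_j=-\min F_j=\frac12$. Then $\osc\sum a_jF_j=\max|a_j|$ for all finite
sums, and we obtain

\begin{cor}
If $b_1(M)>0$, the group of finitely supported real sequences with the supremum
norm embeds isometrically in $\Ham(M,\omega)$. In particular so does every finite
metric space.
\end{cor}

The proof uses the \emph{heavy} subsets of Entov and Polterovich
\cite{EP:rigid}, whose definition is recalled in Section \ref{sec:setup}. The
first of the two difficulties above is resolved by a rigidity theorem. For
$m\ge1$ let $M_m\to M$ be the $m$-fold cyclic cover determined by $\theta$, and
let $\theta_m:M_m\to\R/m\Z$ be the lift of $\theta$.

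\begin{thm}\label{thm:heavy}
Let $\theta$ be essential. For every sufficiently large prime $m$, every fiber of
$\theta_m$ is a heavy subset of $M_m$.
\end{thm}

The reason is simple to state. A fiber and its deck translates cut $M_m$ into
$m$ identical pieces. If the fiber were not heavy, the Floer cohomology of $M_m$
would be a direct sum of $m$ identical contributions. By the PSS isomorphism the
total Betti number of $M_m$ would then be divisible by $m$, and for large primes
$m$ it never is.

The second difficulty is resolved by working in one factor of quantum cohomology
at a time. We call an idempotent $e$ of the even quantum cohomology
\emph{local} if the factor which it generates is a local ring.

\begin{thm}\label{thm:lower}
Let $q:N\to M$ be a finite connected cover and let $e$ be a local idempotent of
$(N,q^*\omega)$. Suppose that $K_0,K_1\subset M$ are compact sets whose preimages
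in $N$ are both $e$-heavy. Then for every $H\in C^\infty(M)$,
\[
\|\phi^1_H\|\ \ge\ \min_{K_1}H-\max_{K_0}H .
\]
\end{thm}

Theorem \ref{thm:heavy} provides a whole circle of heavy sets, while there are
only finitely many local idempotents. Theorem \ref{thm:main} will follow from
this by the pigeonhole principle.

\subsection{Further consequences and relation to earlier work}

\subsubsection{The case where $b_1=0$}

The same method applies to many manifolds without essential maps.

\begin{thm}\label{thm:amalgam}
Suppose that $\pi_1(M)$ surjects onto an amalgam $A*_CB$ of finite groups with
$A\ne C\ne B$. Then there is a smooth map $\vartheta:M\to S^1$ satisfying
\eqref{eq:isometry}. In particular $\Ham(M,\omega)$ has infinite Hofer diameter.
\end{thm}

The infinite dihedral group and $SL_2(\Z)$ are such amalgams. By \cite{gompf}
every finitely presented group is the fundamental group of a closed symplectic
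$4$-manifold. We do not prove Conjecture \ref{conj} in general. In particular the
simply connected case is left open; see Section \ref{sec:discussion}.

\subsubsection{Previously known cases of the conjecture}

Lalonde and McDuff \cite{LM:II} treated surfaces of positive genus and their
products with other manifolds. Polterovich \cite{polterovich:diameter} treated
$S^2$, Schwarz \cite{schwarz} symplectically aspherical manifolds, and Entov and
Polterovich \cite{EP:calabi} complex projective spaces and some other monotone
manifolds. Ostrover's construction \cite{ostrover} shows that the universal cover
of $\Ham(M,\omega)$ always has infinite diameter. McDuff
\cite{mcduff:monodromy} transferred this to $\Ham(M,\omega)$ under conditions on
the Chern class and the Gromov--Witten invariants, which ensure that the
asymptotic spectral invariants descend from the universal cover. She also showed
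that they do not always descend.

Quasi-flats of large dimension were constructed by Py \cite{py} when $M$ contains
a $\pi_1$-injective Lagrangian submanifold of nonpositive curvature. Usher
\cite{usher:depth} obtained infinite dimensional ones when $M$ carries a
nonconstant autonomous Hamiltonian all of whose contractible closed orbits are
constant. For $S^2$, quasi-flats of every dimension are due to
Cristofaro-Gardiner, Humili\`ere and Seyfaddini \cite{CGHS}, and infinite
dimensional flats to Polterovich and Shelukhin \cite{PS}.

These results require information on holomorphic spheres, on periodic orbits, or
on special submanifolds or product decompositions. The hypotheses of Theorems
\ref{thm:main} and \ref{thm:amalgam} involve only the fundamental group. To our
knowledge no hypothesis of this kind was known to suffice in dimensions greater
than two.

\subsubsection{Sources of the method}

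Theorem \ref{thm:heavy} rests on Varolgunes' Mayer--Vietoris sequence
\cite{varolgunes} and on the characterization of heaviness by Mak, Sun and
Varolgunes \cite{MSV}. In those papers and in \cite{DGPZ} the sequence is used to
find \emph{one} rigid fiber of an involutive map. The divisibility argument,
which reaches \emph{every} fiber, appears to be new. Covering spaces were used to
estimate the Hofer norm in \cite{LM:II}, and cyclic covers were used to study
nonseparating contact hypersurfaces in \cite{ABW}.

The use of disjoint heavy sets to bound spectral norms from below comes from
\cite{EP:rigid}. The study of loops through the powers of their Seidel elements
comes from \cite{EP:calabi,mcduff:monodromy}. When the factor generated by $e$ is
a field, Lemma \ref{lem:local} below is implicit in \cite{EP:calabi}, but in that
case two $e$-heavy sets always intersect. The factors that matter here have
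nilpotent elements.

\section{Set-up of the Floer theoretic invariants}\label{sec:setup}

In this section $(N,\omega)$ is an arbitrary closed connected symplectic
manifold. We state the results from Floer theory that will be used, namely
Theorems \ref{thm:spectral}, \ref{thm:SH} and \ref{thm:MSV}. In this generality
they rely on virtual techniques over $\Q$. Holomorphic curves enter the paper
only through these three statements.

\subsection{Quantum cohomology and its local factors}

Let
\[
\Lambda=\Big\{\sum_{i\ge0}a_iT^{\lambda_i}\ \Big|\ a_i\in\Q,\ \lambda_i\in\R,\
\lambda_0<\lambda_1<\cdots,\ \lambda_i\to\infty\Big\}
\]
be the Novikov field, and let $QH(N)=H^*(N;\Q)\otimes\Lambda$ with the quantum
product $*$. For a nonzero element $a=\sum a_iT^{\lambda_i}$ of $\Lambda$ or of
$QH(N)$ put
\[
\ell(a)=-\min\{\lambda_i\mid a_i\ne0\},
\]
and put $\ell(0)=-\infty$. Then $|\cdot|=\exp\ell(\cdot)$ is a complete
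non-Archimedean absolute value on $\Lambda$, trivial on $\Q$, and $\exp\ell$ is a
norm on $QH(N)$.

The even part $QH^{\ev}(N)$ is a finite dimensional commutative
$\Lambda$-algebra, hence a product of local Artinian algebras. Accordingly
\begin{equation}\label{eq:idempotents}
1=e_1+\cdots+e_\nu,\qquad \nu\le\dim H^{\ev}(N;\Q),
\end{equation}
where the $e_i$ are nonzero pairwise orthogonal idempotents and each
$e_i*QH^{\ev}(N)$ is local. These are the \emph{local idempotents} of $N$.

\subsection{Spectral invariants}

A Hamiltonian $H$ is \emph{normalized} if each $H_t$ has mean value zero. We
denote by $\tphi_H$ the class of the path $\{\phi^t_H\}_{0\le t\le1}$ in the
universal cover $\tHam(N)$. The spectral invariant $c(a,H)$ is the action level
of the image of $a$ under the PSS isomorphism. We use the sign conventions of
\cite{EP:rigid}.

\begin{thm}[\cite{oh:construction,usher:deformed,FOOO}; for (S5) see
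\cite{seidel,mcduff:monodromy}]\label{thm:spectral}
The real numbers $c(a,H)$, defined for $0\ne a\in QH(N)$ and
$H\in C^\infty([0,1]\times N)$, have the following properties.
\begin{itemize}
\item[(S1)] $c(a,0)=\ell(a)$, and
$c(a,H)-c(a,G)\le\int_0^1\max(H_t-G_t)\,dt$.
\item[(S2)] $c(a+b,H)\le\max\{c(a,H),c(b,H)\}$ if $a+b\ne0$.
\item[(S3)] For normalized $H$, the number $c(a,H)$ depends only on $a$ and
$\tphi_H$. We denote it by $c(a,\tphi_H)$.
\item[(S4)] $c(a*b,\tphi\tpsi)\le c(a,\tphi)+c(b,\tpsi)$ if $a*b\ne0$.
\item[(S5)] For each $g\in\pi_1(\Ham(N))\subset\tHam(N)$ there is an invertible
$S\in QH^{\ev}(N)$ such that $c(a,g\tphi)=c(S*a,\tphi)$ for all $a$ and $\tphi$.
\end{itemize}
\end{thm}

The element $S$ is the Seidel element of $g$ or of $g^{-1}$, depending on
conventions. We will need nothing about it beyond its invertibility.

\subsection{Heavy subsets}

Let $e\in QH^{\ev}(N)$ be a nonzero idempotent and let $H\in C^\infty(N)$. By
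(S1), adding a constant to $H$ adds the same constant to $c(e,H)$. By (S4) the
sequence $c(e,kH)$ is subadditive, and by (S1) it is at least
$\ell(e)+k\min H$. So the limit
\[
\zeta_e(H)=\lim_{k\to\infty}\frac{c(e,kH)}k
\]
exists. Again by (S1), $\zeta_e(H)-\zeta_e(G)\le\max(H-G)$. Hence $\zeta_e$
extends to a monotone functional on continuous functions, and
$\zeta_e(H+r)=\zeta_e(H)+r$ for constants $r$.

\begin{defn}[\cite{EP:rigid}]
A nonempty compact set $K\subset N$ is \emph{$e$-heavy} if
$\zeta_e(H)\ge\min_KH$ for all continuous $H$. It is \emph{heavy} if it is
$1$-heavy.
\end{defn}

A compact set containing an $e$-heavy set is $e$-heavy. We need two more
elementary properties, the first of which goes back to \cite{EP:rigid}.

\begin{lem}\label{lem:some-e}
A heavy set is $e_i$-heavy for at least one local idempotent $e_i$.
\end{lem}

\begin{proof}
Suppose that $K$ is not $e_i$-heavy for any $i$. Then there are functions $H_i$
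with $\min_KH_i=0$ and $\zeta_{e_i}(H_i)<0$. The function $H=\min_iH_i$ is
nonnegative on $K$. By \eqref{eq:idempotents}, (S2) and monotonicity,
\[
\zeta_1(H)\le\max_i\zeta_{e_i}(H)\le\max_i\zeta_{e_i}(H_i)<0 .
\]
So $K$ is not heavy.
\end{proof}

\begin{lem}\label{lem:closed}
Let $Z\subset N$ be compact and let $h:Z\to\Sigma$ be a continuous surjection onto
a metric space. Then the set of $t\in\Sigma$ for which $h^{-1}(t)$ is $e$-heavy is
closed.
\end{lem}

\begin{proof}
Suppose that $t_j\to t$ and that each $h^{-1}(t_j)$ is $e$-heavy. Given $H$,
choose $x_j\in h^{-1}(t_j)$ with $H(x_j)\le\zeta_e(H)$. A subsequence converges to
a point $x\in h^{-1}(t)$, and $H(x)\le\zeta_e(H)$.
\end{proof}

\subsection{Relative symplectic cohomology}

Varolgunes \cite{varolgunes} associates to each compact set $K\subset N$ a module
over the valuation ring of $\Lambda$, the relative symplectic cohomology of $K$.
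We denote its tensor product with $\Lambda$ by $SH_N(K)$. A smooth map $N\to\R^k$
is \emph{involutive} if its components Poisson commute.

\begin{thm}[\cite{varolgunes}]\label{thm:SH}
The $\Lambda$-vector spaces $SH_N(K)$ satisfy the following.
\begin{itemize}
\item[(R1)] $SH_N(\emptyset)=0$ and $SH_N(N)\cong H^*(N;\Q)\otimes\Lambda$.
\item[(R2)] $SH_N(\psi(K))\cong SH_N(K)$ for every symplectomorphism $\psi$ of
$N$.
\item[(R3)] If $K$ and $K'$ are preimages of closed sets under one involutive
map, there is a long exact sequence
\[
\cdots\to SH_N(K\cup K')\to SH_N(K)\oplus SH_N(K')\to SH_N(K\cap K')\to\cdots .
\]
\end{itemize}
\end{thm}

The second part of (R1) is a form of the PSS isomorphism. No regularity of $K$ or
$K'$ is required in (R3).

\begin{thm}[\cite{MSV}]\label{thm:MSV}
A compact set $K\subset N$ is heavy if and only if $SH_N(K)\ne0$.
\end{thm}

\section{The family of cyclic covers}\label{sec:covers}

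This section is purely topological. Fix an essential map $\theta:M\to S^1$, and
let $n_\theta\ge1$ be the generator of $\theta_*\pi_1(M)\subset\Z$. Define
\begin{align*}
M_m&=\{(x,t)\in M\times\R/m\Z\mid\theta(x)=t \bmod 1\},\\
M_\infty&=\{(x,t)\in M\times\R\mid\theta(x)=t\bmod 1\}.
\end{align*}
We write $q(x,t)=x$ and $\theta_m(x,t)=t$, and we give $M_m$ the symplectic form
$q^*\omega$. The deck transformation
\begin{equation}\label{eq:deck}
\tau(x,t)=(x,t+1)
\end{equation}
is a symplectomorphism. The cover $M_m$ is connected when $m$ is prime to
$n_\theta$. We denote by $b(M_m)=\dim H^*(M_m;\Q)$ its total Betti number. The
following computation is in the spirit of \cite{milnor}.

\begin{prop}\label{prop:betti}
There are integers $b_\infty\ge0$ and $s\ge1$ such that
\[
b(M_m)=m\,b_\infty+2s
\]
for all sufficiently large primes $m$.
\end{prop}

\begin{proof}
Lift a finite cell decomposition of $M$ to $M_\infty$. The rational cellular
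chain complex $C$ of $M_\infty$ is a finite complex of finitely generated free
modules over $R=\Q[z,z^{-1}]$, where $z$ acts by \eqref{eq:deck}. The cellular
chain complex of $M_m$ is $C/(z^m-1)C$.

Since $R$ is a principal ideal domain, $C$ is the direct sum of some number
$b_\infty$ of complexes consisting of a single copy of $R$, and of finitely many
two-term complexes
\[
R\xrightarrow{\ p_j\ }R,\qquad 0\ne p_j\in\Q[z].
\]
Modulo $z^m-1$, a summand of the first kind has homology of dimension $m$. For a
summand of the second kind, the kernel and the cokernel both have dimension
$\deg\gcd(p_j,z^m-1)$. Hence
\[
b(M_m)=m\,b_\infty+2\sum_j\deg\gcd(p_j,z^m-1).
\]
Let $m$ be a prime with $m-1>\deg p_j$ for all $j$. The polynomial
$(z^m-1)/(z-1)$ is irreducible of degree $m-1$, so it is prime to every $p_j$.
The last sum therefore equals
\[
s=\#\{j\mid p_j(1)=0\}.
\]

It remains to see that $s\ge1$. The torsion submodule of $H_*(C)$ is
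$\bigoplus_jR/(p_j)$. The space $M_\infty$ has $n_\theta$ components, which $z$
permutes cyclically, so $H_0(C)\cong R/(z^{n_\theta}-1)$. This module contains a
nonzero element killed by $z-1$. Hence $z-1$ divides some $p_j$.
\end{proof}

\begin{choice}[Degree of the cover]\label{choice:m}
We fix an integer $m\ge3$, prime to $n_\theta$, which does not divide $b(M_m)$,
and we put $N=M_m$.
\end{choice}

By Proposition \ref{prop:betti}, every sufficiently large prime is an admissible
choice, since $b(M_m)\equiv2s\pmod m$ and $0<2s<m$.

\section{Heaviness of the fibers}

We now prove Theorem \ref{thm:heavy}, for any $m$ as in Choice \ref{choice:m}.

\begin{proof}[Proof of Theorem \ref{thm:heavy}]
Fix $t\in\R/m\Z$. For $j=0,\ldots,m-1$ put
\[
Y_j=\theta_m^{-1}(t+j),\qquad X_j=\theta_m^{-1}\big([t+j,t+j+1]\big).
\]
The map
\[
\Big(\cos\frac{2\pi\theta_m}m,\ \sin\frac{2\pi\theta_m}m\Big):N\to\R^2
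\]
is involutive. Hence (R3) applies to the preimages under $\theta_m$ of any two
closed subsets of $\R/m\Z$.

Suppose that $Y_0$ is not heavy. Then $SH_N(Y_0)=0$ by Theorem \ref{thm:MSV}.
Since $Y_j=\tau^j(Y_0)$, (R2) gives $SH_N(Y_j)=0$ for all $j$. The sets $Y_0$ and
$Y_{m-1}$ are disjoint, so (R1) and (R3) also give $SH_N(Y_0\cup Y_{m-1})=0$.

Put $Z_j=X_0\cup\cdots\cup X_{j-1}$ for $1\le j\le m$. Then
$Z_{j+1}=Z_j\cup X_j$, and
\[
Z_j\cap X_j=
\begin{cases}
Y_j&\text{for }1\le j\le m-2,\\
Y_{m-1}\cup Y_0&\text{for }j=m-1 .
\end{cases}
\]
In each case $SH_N(Z_j\cap X_j)=0$, and (R3) yields
\[
SH_N(Z_{j+1})\cong SH_N(Z_j)\oplus SH_N(X_j).
\]
Since $Z_1=X_0$ and $Z_m=N$, induction and (R1) show that
\[
H^*(N;\Q)\otimes\Lambda\cong\bigoplus_{j=0}^{m-1}SH_N(X_j).
\]
Finally $X_j=\tau^j(X_0)$, so the summands are isomorphic to each other by (R2).
Thus
\[
b(N)=m\,\dim_\Lambda SH_N(X_0),
\]
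which contradicts Choice \ref{choice:m}.
\end{proof}

\section{Estimate of Hamiltonian loops on a local factor}\label{sec:loops}

In this section $q:N\to M$ is any finite connected cover, possibly the trivial
one, and $e$ is a local idempotent of $N$. We prove Theorem \ref{thm:lower}.

\subsection{Growth of the powers of a unit}

On a local factor all eigenvalues of a given element have the same absolute
value. The growth of its positive powers is therefore cancelled by that of its
negative powers.

\begin{lem}\label{lem:local}
For every invertible $S\in QH^{\ev}(N)$ there is a constant $C$ such that
\[
\ell(S^k*e)+\ell(S^{-k}*e)\le C\qquad\text{for all }k\ge0 .
\]
\end{lem}

\begin{proof}
Let $\mathfrak n$ be the maximal ideal of $\mathcal A=e*QH^{\ev}(N)$, and choose
$r$ with $\mathfrak n^r=0$. The residue field $\mathcal A/\mathfrak n$ is a finite
extension of $\Lambda$, and it is separable because the characteristic is zero.
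Lifting a primitive element by Hensel's lemma, we obtain a subfield
$L\subset\mathcal A$ containing $\Lambda e$ with $\mathcal A=L\oplus\mathfrak n$.
Since $\Lambda$ is complete, its absolute value extends to an absolute value
$|\cdot|$ on $L$.

The element $S*e$ is a unit of $\mathcal A$. So $S*e=\lambda*(e+x)$ with
$0\ne\lambda\in L$ and $x\in\mathfrak n$. For every $k\in\Z$,
\[
S^k*e=\sum_{j=0}^{r-1}\binom kj\,\lambda^k*x^j,\qquad x^0:=e .
\]
Linear maps between finite dimensional normed spaces over a complete field are
bounded. Applying this to the $\Lambda$-linear maps $L\to QH(N)$,
$\mu\mapsto\mu*x^j$, we find $C_0$ such that
\[
\ell(\mu*x^j)\le\log|\mu|+C_0\qquad\text{for }\mu\in L,\ 0\le j<r .
\]
The binomial coefficients are integers, so they have absolute value at most one
in $\Lambda$. Hence $\ell(S^k*e)\le k\log|\lambda|+C_0$ for all $k\in\Z$. Adding
the inequalities for $k$ and $-k$ proves the lemma with $C=2C_0$.
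\end{proof}

\subsection{The spectral norm of the factor}

For $\tphi\in\tHam(N)$ define
\[
\gamma_e(\tphi)=c(e,\tphi)+c(e,\tphi^{-1}).
\]
Since $e*e=e$, property (S4) gives
\begin{equation}\label{eq:triangle}
\gamma_e(\tphi\tpsi)\le\gamma_e(\tphi)+\gamma_e(\tpsi).
\end{equation}
The inverse of the flow of $G$ is generated by $-G_t\circ\phi^t_G$. So (S1) gives
\begin{equation}\label{eq:length}
\gamma_e(\tphi_G)\le2\ell(e)+\int_0^1\osc G_t\,dt .
\end{equation}

\begin{prop}\label{prop:loop}
For every $g\in\pi_1(\Ham(N))$, the sequence $\gamma_e(g^k)$ is bounded above.
\end{prop}

\begin{proof}
Let $S$ be as in (S5). Substituting $S^{-1}*a$ for $a$ and $g^{-1}\tphi$ for
$\tphi$ there, we get $c(a,g^{-1}\tphi)=c(S^{-1}*a,\tphi)$. By induction and (S1),
\[
c(e,g^k)=\ell(S^k*e)\qquad\text{for all }k\in\Z .
\]
Now apply Lemma \ref{lem:local}.
\end{proof}

The bound depends on $g$. This does no harm, because we will let $k\to\infty$
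before taking the infimum over paths.

\subsection{Lower bound for the Hofer norm}

\begin{prop}\label{prop:hofer}
For every $H\in C^\infty(M)$,
\[
\zeta_e(H\circ q)+\zeta_e(-H\circ q)\le\|\phi^1_H\| .
\]
\end{prop}

\begin{proof}
The flow of a Hamiltonian $G$ on $M$ lifts to the flow of $G\circ q$ on $N$.
Lifting is compatible with products of paths and with homotopies fixing the end
points. It therefore defines a homomorphism
\[
q^*:\tHam(M)\to\tHam(N),\qquad q^*\tphi_G=\tphi_{G\circ q}.
\]

Let $G$ be any time-dependent Hamiltonian on $M$ with $\phi^1_G=\phi^1_H$, and
put $D=\int_0^1\osc G_t\,dt$. Then $\tphi_H=g\,\tphi_G$ for some
$g\in\pi_1(\Ham(M))$. The end point of $q^*g$ covers the identity of $M$, so it
belongs to the finite group of deck transformations. Hence there is $r\ge1$ with
\[
\widehat g:=q^*(g^r)\in\pi_1(\Ham(N)).
\]
Since $g$ is central in $\tHam(M)$, for every $k\ge1$ we have
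\[
\tphi_{rkH\circ q}=(q^*\tphi_H)^{rk}=\widehat g^{\,k}\,(\tphi_{G\circ q})^{rk}.
\]
The last factor is represented by a path of Hofer length $rkD$. By
\eqref{eq:triangle} and \eqref{eq:length},
\[
c(e,rkH\circ q)+c(e,-rkH\circ q)=\gamma_e(\tphi_{rkH\circ q})
\le\gamma_e(\widehat g^{\,k})+2\ell(e)+rkD .
\]
In the equality on the left, the constants needed to normalize $\pm H$ cancel.
Divide by $rk$ and let $k\to\infty$. By Proposition \ref{prop:loop} we obtain
\[
\zeta_e(H\circ q)+\zeta_e(-H\circ q)\le D .
\]
Taking the infimum over $G$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Since $q^{-1}(K_1)$ and $q^{-1}(K_0)$ are $e$-heavy,
\[
\zeta_e(H\circ q)\ge\min_{K_1}H,\qquad \zeta_e(-H\circ q)\ge-\max_{K_0}H .
\]
Add these inequalities and use Proposition \ref{prop:hofer}.
\end{proof}

\section{Wrap-up of the proof of Theorem \ref{thm:main}}

Since $\Phi_\theta$ is a homomorphism,
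$d(\Phi_\theta(F),\Phi_\theta(F'))=\|\Phi_\theta(F'-F)\|$. The flow of
$F\circ\theta$ shows that $\|\Phi_\theta(F)\|\le\osc F$. The same remarks apply to
$\vartheta$. So we only have to bound $\|\Phi_\theta(F)\|$ and
$\|\Phi_\vartheta(F)\|$ from below.

Let $q:N\to M$ be the cover of Choice \ref{choice:m}, with local idempotents
$e_1,\ldots,e_\nu$. Put
\[
E_i=\{t\in S^1\mid(\theta\circ q)^{-1}(t)\text{ is $e_i$-heavy}\}.
\]
An essential map is surjective, and the sets $E_i$ are closed by Lemma
\ref{lem:closed}. Each fiber of $\theta\circ q$ contains a fiber of $\theta_m$, so
it is heavy by Theorem \ref{thm:heavy}. Lemma \ref{lem:some-e} then gives
\begin{equation}\label{eq:cover}
S^1=E_1\cup\cdots\cup E_\nu .
\end{equation}
For $t_0,t_1\in E_i$, apply Theorem \ref{thm:lower} to $H=F\circ\theta$,
$K_0=\theta^{-1}(t_0)$ and $K_1=\theta^{-1}(t_1)$. The result is
$F(t_1)-F(t_0)\le\|\Phi_\theta(F)\|$. In other words,
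\begin{equation}\label{eq:diam}
\diam F(E_i)\le\|\Phi_\theta(F)\|\qquad
\text{for all }F\in C^\infty(S^1)\text{ and all }i .
\end{equation}

(1). By \eqref{eq:cover}, the interval $F(S^1)$ is the union of the $\nu$ sets
$F(E_i)$. Its length is thus at most the sum of their diameters, and
\eqref{eq:diam} gives
\[
\osc F\le\nu\,\|\Phi_\theta(F)\| .
\]
This proves the first statement with $\kappa=1/\nu$.

(2). A circle is not a finite union of closed nowhere dense sets. So some $E_i$
contains a closed arc $I$ of positive length. Choose a smooth map
$\sigma:S^1\to S^1$ of degree one which is constant outside $I$. Then
$\sigma(I)=S^1$, and so $(F\circ\sigma)(E_i)=F(S^1)$ for every $F$. Since
$\Phi_\vartheta(F)=\Phi_\theta(F\circ\sigma)$, the inequality \eqref{eq:diam}
applied to $F\circ\sigma$ reads
\[
\osc F\le\|\Phi_\vartheta(F)\| .
\]
This completes the proof of Theorem \ref{thm:main}. \qed

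\section{Variants of the main theorem}\label{sec:variants}

\subsection{Hypersurfaces which become nonseparating in a cover}

The essential map was needed only on a cover of $M$. On $M$ itself it is enough
to have a family of disjoint sets lying under its fibers.

\begin{thm}\label{thm:virtual}
Let $Y\subset M$ be a closed cooriented hypersurface, not necessarily connected.
Suppose that there is a finite connected cover $M'\to M$ in which some component
of the preimage of $Y$ does not separate. Then there is a smooth map
$\vartheta:M\to S^1$ satisfying \eqref{eq:isometry}.
\end{thm}

\begin{proof}
Fix a tubular neighborhood $Y\times[0,1]\subset M$ of $Y$. Let $Y'\subset M'$ be
a nonseparating component of the preimage of $Y$, with the lifted neighborhood
$Y'\times[0,1]$. Choose a smooth nondecreasing function $\rho:[0,1]\to[0,1]$
which is $0$ near $0$, is $1$ near $1$, and satisfies $\rho(t)=t$ on
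$[\frac14,\frac34]$. Define $\theta':M'\to S^1$ to be $\rho(t)\bmod1$ at
$(y,t)\in Y'\times[0,1]$ and $0$ elsewhere. Some loop meets $Y'$ transversely in
exactly one point, and $\theta'$ has degree $\pm1$ on that loop. So $\theta'$ is
essential.

Apply Theorem \ref{thm:heavy} to $\theta'$. Let $N\to M'$ be the resulting cover
and let $q:N\to M$ be the composite. For $t\in[\frac13,\frac23]$ the fiber of
$\theta'$ over $t$ is $Y'\times\{t\}$. Hence $q^{-1}(Y\times\{t\})$ contains a
heavy set, and is heavy. By Lemmas \ref{lem:some-e} and \ref{lem:closed}, the
interval $[\frac13,\frac23]$ is a finite union of closed sets, on each of which
$q^{-1}(Y\times\{t\})$ is $e$-heavy for one fixed local idempotent $e$. One of
these sets contains an interval $[a,b]$ with $a<b$.

Choose a smooth function $\sigma:[0,1]\to[0,1]$ equal to $0$ on $[0,a]$ and to $1$
on $[b,1]$. Define $\vartheta:M\to S^1$ to be $\sigma(t)\bmod1$ on
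$Y\times[0,1]$ and $0$ elsewhere. For each $F$, the function $F\circ\vartheta$
equals $\max F$ on some $Y\times\{t_1\}$ and $\min F$ on some $Y\times\{t_0\}$,
with $t_0,t_1\in[a,b]$. Theorem \ref{thm:lower} gives
$\|\Phi_\vartheta(F)\|\ge\osc F$, and \eqref{eq:isometry} follows as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:amalgam}]
Let $\Gamma=A*_CB$. Let $W$ be the double mapping cylinder of
$K(A,1)\leftarrow K(C,1)\to K(B,1)$, so that $W$ is a $K(\Gamma,1)$. Choose a map
$f:M\to W$ inducing the given surjection on fundamental groups. After perturbing
the interval coordinate of $f$, we may assume that it is smooth near its level
$\frac12$ and has $\frac12$ as a regular value. Then
\[
Y=f^{-1}\big(K(C,1)\times\{\tfrac12\}\big)
\]
is a closed cooriented hypersurface.

The group $\Gamma$ is infinite and has a free subgroup $\Gamma'$ of finite index,
which acts freely on the Bass--Serre tree $\mathcal T$ \cite{serre}. Let $W'\to W$
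be the cover corresponding to $\Gamma'$, and let $M'\to M$ be its pull-back. The
cover $M'$ is connected, and the composite
\[
M'\to W'\to\mathcal T/\Gamma'
\]
induces a surjection of $\pi_1(M')$ onto
$\pi_1(\mathcal T/\Gamma')=\Gamma'\ne1$.

Choose an edge on an embedded cycle of the finite graph $\mathcal T/\Gamma'$. The
preimage in $M'$ of its midpoint is a union of components of the preimage of $Y$.
It has nonzero intersection number with any loop in $M'$ whose image is homotopic
to that cycle. So one of these components does not separate, and Theorem
\ref{thm:virtual} applies.
\end{proof}

\subsection{A criterion without the fundamental group}

Theorem \ref{thm:lower} is also of use for the trivial cover.

\begin{cor}\label{cor:criterion}
Suppose that $M$ contains more than $\dim H^{\ev}(M;\Q)$ pairwise disjoint heavy
sets. Then there is a nonconstant function $f$ for which \eqref{eq:small} holds
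for all $\varepsilon>0$. In particular $\Ham(M,\omega)$ has infinite Hofer
diameter.
\end{cor}

\begin{proof}
By \eqref{eq:idempotents} and Lemma \ref{lem:some-e}, two of the sets, say $K_0$
and $K_1$, are $e$-heavy for the same local idempotent $e$. Choose a smooth
$f:M\to[0,1]$ equal to $0$ on $K_0$ and to $1$ on $K_1$, and apply Theorem
\ref{thm:lower} to $\varepsilon f$.
\end{proof}

\section{Discussion and an example}\label{sec:discussion}

\subsection{An example: blow-ups of ruled surfaces}

Let $M$ be the blow-up of $\Sigma_g\times S^2$ at $r$ points, where $g\ge1$, with
an arbitrary symplectic form. Let $\theta$ represent a primitive class in
$H^1(M;\Z)=H^1(\Sigma_g;\Z)$. Then $M_m$ is diffeomorphic to the blow-up of
$\Sigma_{g'}\times S^2$ at $mr$ points, where $2g'-2=m(2g-2)$. Hence
\[
b(M_m)=2(2g'+2)+mr=m(4g-4+r)+8 ,
\]
and $m=3$ is already admissible in Choice \ref{choice:m}. All fibers of
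$\theta_3$ are therefore heavy, including singular fibers and fibers that cut
through exceptional spheres. The areas of those spheres play no role, and neither
the closed characteristics of the fibers nor the Hamiltonian loops of $M$ have to
be determined.

By contrast, if $\theta$ is null-homotopic then $M_m$ consists of $m$ copies of
$M$, and $b(M_m)=m\,b(M)$. The divisibility argument then gives nothing. This is
as it should be, since every level of the height function on $S^2$ other than the
equator is displaceable.

\subsection{What remains open}

We have not shown that one can take $\kappa=1$ in Theorem \ref{thm:main} (1) for
every essential map. This would follow if one of the sets $E_i$ in
\eqref{eq:cover} were always the whole circle.

A counterexample to Conjecture \ref{conj} must now satisfy several restrictions.
Its first Betti number is zero. By Theorem \ref{thm:virtual}, every component of
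the preimage of every closed cooriented hypersurface separates, in every finite
cover. By Corollary \ref{cor:criterion}, it contains at most
$\dim H^{\ev}(M;\Q)$ pairwise disjoint heavy sets. These conditions do occur
together. They hold for $\mathbb{CP}^n$, where the diameter is infinite for a
different reason, namely that the Calabi quasimorphism descends to the
Hamiltonian group \cite{EP:calabi}. A proof of the full conjecture would
therefore need an ingredient beyond those used here.

\end{document}
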